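\documentclass[12pt,oneside,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\good}{\mathcal{G}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\Leb}{\mathcal{L}}
\newcommand{\dens}{\mathfrak{g}}
\newcommand{\hX}{\hat{X}}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title[The Minimizing Sard Conjecture]{The Minimizing Sard Conjecture in analytic sub-Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Carnot groups, sub-Riemannian geometry, abnormal minimizers, optimal transport}
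\subjclass[2010]{53C17, 49Q20, 22E25}

\begin{document}

\begin{abstract}
We prove the Minimizing Sard Conjecture for all complete real-analytic sub-Riemannian manifolds, and in particular for all Carnot groups. That is, the abnormal length minimizers leaving a point reach only a set of measure zero, and the distance from the point is analytic on an open set of full measure. The same argument gives existence and uniqueness of optimal transport maps for the squared distance.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A real-analytic sub-Riemannian manifold is a connected analytic manifold \(M\) of dimension \(N\) with analytic vector fields \(X=(X_1,\dots,X_r)\) whose iterated brackets span every tangent space. A \emph{horizontal curve} with control \(v\in L^2\) is a solution of
\[
\dot\gamma=v\cdot X(\gamma)=\sum_{i=1}^r v_iX_i(\gamma),
\]
and the distance \(d(x,y)\) is the infimum of \(\int|v|\) over horizontal curves from \(x\) to \(y\). The fields need not be independent, so the definition covers every analytic bracket generating distribution with an analytic metric. Examples include all Carnot groups, and more generally all left-invariant structures on connected Lie groups.

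A horizontal curve is \emph{abnormal} if its control is a critical point of the endpoint map \(v\mapsto\gamma(1)\). Every length minimizer is abnormal or \emph{normal}, and the normal ones are analytic curves given by a Hamiltonian flow, see \cite{ABB}. Abnormal curves can be very complicated. Hakavuori \cite{Hak} showed that trajectories of arbitrary polynomial ODEs lift to abnormal curves in Carnot groups. Abnormal minimizers can be nonsmooth \cite{CJM} and can branch, even in Carnot groups \cite{RSS}. The Sard Conjecture, which predicted that the abnormal curves from a point reach only a null set, has recently been disproved for smooth distributions \cite{LRT}, including equiregular ones \cite{WZ}.

For the distance only the minimizing curves matter. The Minimizing Sard Conjecture states that the abnormal \emph{minimizers} from a point reach only a null set, see \cite[Conjecture~1]{RT} and \cite[Problem~III]{Agr14}. In general this set was only known to be closed and nowhere dense \cite{RT,Agr09}. The conjecture has been verified for generic structures of rank at least 3 \cite{CJT}, for Carnot groups of step at most 3 \cite{LMOPV}, for distributions of corank 2 and generic distributions \cite{Rif}, and for a class of metabelian Lie groups \cite{LLNPR}.

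These results rely on restrictions on the abnormal curves that can occur, and by \cite{Hak} few such restrictions are available in Carnot groups of high step. This leaves two questions:
\begin{itemize}
\item Is almost every point reached by a unique and normal minimizer, however complicated the abnormal curves are?
\item Is the sub-Riemannian distance differentiable almost everywhere?
\end{itemize}
The following theorem answers both in the analytic category, with no assumption on the rank, step or growth vector.

\begin{theorem}\label{thm-sard}
Let \(M\) be a complete real-analytic sub-Riemannian manifold and let \(x_0\in M\). Then the endpoints of the abnormal length minimizers starting from \(x_0\) form a set of measure zero. Moreover, there is an open set of full measure on which \(d(x_0,\cdot)\) is analytic, and each of its points is joined to \(x_0\) by a unique minimizer.
\end{theorem}

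The proof applies to any infimal convolution of a continuous function on a compact set with the squared distance, see Theorem~\ref{thm-general} for the precise statement. It therefore also solves the Monge problem.

\begin{theorem}\label{thm-monge}
Let \(M\) be a complete real-analytic sub-Riemannian manifold. Let \(\mu,\nu\) be compactly supported probability measures on \(M\), with \(\mu\) absolutely continuous. Then there is a unique optimal plan from \(\mu\) to \(\nu\) for the cost \(d^2\), and it is induced by a map \(T\). For \(\mu\)-almost every \(x\), the minimizer from \(x\) to \(T(x)\) is unique and normal.
\end{theorem}

Theorem~\ref{thm-monge} extends McCann's theorem \cite{McC} from the Riemannian setting. The sub-Riemannian versions in \cite{AR,AL,FR} concern the Heisenberg group or assume regularity of the distance. Since normal curves are analytic, it also follows that \(M\) is essentially non-branching in the sense of \cite{RS}.

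The proof does not classify abnormal curves. Suppose that the points without a unique normal minimizer have positive measure. Blowing up at these points along moving curves produces Carnot groups, and one of least homogeneous dimension is selected. In all further blow-ups this choice forces the minimizers ending at proximal points to be polynomial curves of bounded degree. A flow along such curves that is injective for a long time nearly preserves volume, so the value function is nearly harmonic at most stopping scales. A square function estimate then gives quadratic bounds for the value function at all scales on a set of positive measure. These bounds imply normality, which is a contradiction.

Touching the distance from below to find normal minimizers is an idea from \cite{RT,Agr09}. The anisotropic charts follow \cite{NSW,Bel}, the combination of a stopping time with a square function follows \cite{DS}, and analyticity was used to control Jacobians along normal curves in \cite{BR}.

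\subsection{Structure of the paper}
Section~\ref{sec-frames} introduces moving frames, a criterion for normality, and the blow-up procedure. The core of the argument is in Section~\ref{sec-model}. Subsection~\ref{ssec-stopping} defines the stopping time, Subsection~\ref{ssec-rigidity} uses the minimality of the homogeneous dimension, Subsection~\ref{ssec-flow} constructs the volume preserving flow, and Subsection~\ref{ssec-harmonic} deduces the harmonic approximation. Section~\ref{sec-square} contains the square function estimate. The main theorems are deduced in Section~\ref{sec-proofs}, and Section~\ref{sec-examples} gives two examples.

\section{Frames and blow-ups}\label{sec-frames}

\subsection{Systems and frames}
Fix a complete analytic sub-Riemannian manifold \(M\), a nonempty compact set \(Y\subset M\), and a continuous function \(c\colon Y\to\RR\).

\begin{definition}\label{def-good}
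A \emph{minimizer to} \(x\in M\) is a horizontal curve \(\gamma\colon[-1,0]\to M\) from \(Y\) to \(x\), together with a control \(v\), that minimizes \(c(\gamma(-1))+\frac12\int|v|^2\). The point \(x\) is \emph{good} if it has exactly one minimizer and this minimizer is normal. The set of good points is denoted by \(\good\).
\end{definition}

Minimizers exist, and those ending in a compact set form a compact set. Hence uniqueness holds on a \(G_\delta\) set and a normal minimizer exists on a \(\sigma\)-compact set, so \(\good\) is Borel.

\begin{definition}\label{def-system}
A \emph{system} \((X,a)\) consists of vector fields \(X_i(t)\) and functions \(a_i(t,\cdot)\), \(i=1,\dots,r\), jointly analytic in space and in time, where time ranges over an interval ending at \(0\). Its trajectories solve \(\dot\gamma=v\cdot X(t,\gamma)\). A function \(V\) is \emph{dominated} if
\begin{equation}\label{eq-dominated}
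V(t',\gamma(t'))\le V(t,\gamma(t))+\int_t^{t'}\Big(\tfrac12|v|^2+a\cdot v\Big)
\end{equation}
for all trajectories and all \(t<t'\). The integral is the \emph{cost}. A trajectory is \emph{calibrated} if equality always holds, with finite values. It is \emph{normal with covector \(p_0\)} if it is the projection of the solution with \(p(0)=p_0\) of the Hamiltonian system of \(\frac12|p\cdot X-a|^2\), with control \(p\cdot X-a\).
\end{definition}

The zero control shows that \(V(0,x)\le V(t,x)\) for \(t\le0\). The original problem gives the system \((X,0)\) and the dominated \emph{value function}
\[
V(t,x)=\min_{y\in Y}\Big(c(y)+\frac{d(y,x)^2}{2(1+t)}\Big),\qquad -1<t\le0,
\]
for which all minimizers are calibrated.

If \(V(0,\cdot)-\psi\) has a local minimum at \(y\) for an analytic function \(\psi\), then \(y\) is a \emph{proximal point} and \(d\psi(y)\) is a \emph{proximal covector}. A calibrated curve ending at \(y\) then locally minimizes the cost minus \(\psi(\gamma(0))\), with free endpoint. By the first variation it is the normal curve with covector \(d\psi(y)\). In particular it is unique.

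Three operations on \((X,a,V)\) preserve domination, calibration and normality.
\begin{enumerate}[label=(\alph*)]
\item \emph{Recentering} by an analytic control \(u\) and an analytic function \(\psi\). Let \(F_t\) be the flow of \(u\cdot X\) with \(F_0=\mathrm{id}\), and let
\[
S(t,y)=\psi(y)+\int_0^t\Big(\tfrac12|u|^2+u\cdot a(s,F_sy)\Big)ds.
\]
The substitution \(x=F_t(y)\), \(v=u+v'\) gives
\[
X'=F_t^*X,\qquad a'=u+a\circ F_t-X'S,\qquad V'=V\circ F_t-S.
\]
The curve \(F_t(y)\) is normal with covector \(d\psi(y)\) if and only if \(a'(t,y)=0\) for all \(t\). When \(a=0\), this reads
\begin{equation}\label{eq-normal}
u(t)=d\psi(y)\cdot(F_t^*X)(t,y).
\end{equation}
\item An analytic time independent change of coordinates.
\item \emph{Scaling} by \(t=\tau t'\) and \(V=hV'\), with \(\tau,h>0\). This gives \(X'=\sqrt{h\tau}\,X\), \(a'=\sqrt{\tau/h}\,a\), and \(v'=\sqrt{\tau/h}\,v\).
\end{enumerate}

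A \emph{frame} is the result of applying finitely many such operations locally to the original problem. Two successive recenterings amount to one recentering by the sum of the controls, so one operation of each type always suffices. In any frame, the value function and the good set at time \(0\) are still denoted by \(V\) and \(\good\).

\subsection{A criterion for normality}
Positive integer weights \(w_1,\dots,w_N\) define dilations \(\delta_\rho\xi=(\rho^{w_j}\xi_j)_j\) on \(\RR^N\). Let \(\norm{\xi}\) be a homogeneous norm, so that \(\norm{\xi}\simeq\sum|\xi_j|^{1/w_j}\). The \emph{order} of the monomial vector field \(\xi^\alpha\partial_j\) is \(\sum_i\alpha_iw_i-w_j\).

\begin{lemma}\label{lem-gronwall}
Let \(V\) be dominated, let \(\rho>0\), and let \(\norm{y}\le\rho\). Suppose that for \(-T\le t\le0\) and \(\norm\xi\le R\),
\begin{gather*}
|X_i\xi_j|\le A(\rho+\norm\xi)^{w_j-1},\qquad |a|\le\kappa(\rho+\norm\xi),\\
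V(0,\xi)\ge V(0,y)-\kappa(\rho+\norm\xi)^2,
\end{gather*}
where \(\kappa\le A\). There is \(C=C(A,T)\) such that, if \(C\rho<R\), every calibrated curve on \([-T,0]\) ending at \(y\) satisfies \(\norm{\gamma(t)}\le C\rho\) and \(\norm{v}_{L^2}\le C\sqrt\kappa\rho\).
\end{lemma}

\begin{proof}
Let \(m(t)=\rho+\int_t^0|v|\) and \(l=2\prod w_j\). The function \((\rho^l+\sum\xi_j^{l/w_j})^{1/l}\) is comparable to \(\rho+\norm\xi\) and has bounded \(X_i\)-derivatives. Thus \(\rho+\norm{\gamma(t)}\lesssim m(t)\) as long as the curve stays in the given region. Calibration and \(V(t,\cdot)\ge V(0,\cdot)\) give
\[
\frac12\int_t^0|v|^2\le V(0,y)-V(0,\gamma(t))+\int_t^0|a||v|\lesssim\kappa\,m(t)^2.
\]
Hence \(m(t-s)\le m(t)+C\sqrt{s}\,m(t-s)\), so \(m\) at most doubles on intervals of a fixed length. This gives \(m\lesssim\rho\) and both estimates.
\end{proof}

\begin{lemma}\label{lem-criterion}
Suppose that in some frame \(a(t,0)=0\), the fields \(X_i(t)\) have no Taylor terms of order less than \(-1\), and \(V(0,\xi)\ge V(0,0)-C\norm\xi^2\) near \(0\). Then the origin is a good point.
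\end{lemma}

\begin{proof}
After undoing the scaling, the frame is a recentering of the original problem along a normal curve defined for \(t\) near \(0\). By completeness this curve extends normally to \([-1,0]\), and the frame extends with it near \(\xi=0\). The Taylor coefficients of order less than \(-1\) are analytic in \(t\), so they vanish on all of \([-1,0]\). Lemma~\ref{lem-gronwall} now applies with \(y=0\), every \(T<1\), and arbitrarily small \(\rho\). Thus every minimizer to the origin has zero control in the frame, so it is the normal curve.
\end{proof}

\subsection{Analytic sequences}
Repeated blow-ups require a class of sequences that is stable under rescaling.

\begin{definition}
A sequence of analytic functions \(f_n\) is an \emph{analytic sequence} on a set if near each point \(z_0\) of the set, and for large \(n\), it has the form \(f_n(z)=F(z,s_n)\). Here \(s_n\to s\) in some \(\RR^m\), and \(F\) is analytic near \((z_0,s)\).
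\end{definition}

Analytic sequences converge in \(C^\infty_{loc}\). They are stable under composition, differentiation, inversion of maps with invertible limit, and solution of ODEs on intervals where the limit solution exists. The next lemma is a form of a finiteness argument of Denef and van den Dries \cite{DvdD}.

\begin{lemma}\label{lem-division}
Let \(f_n\) be an analytic sequence on a product of intervals, and let \(\lambda_n\in\RR\). If \(\lambda_nf_n\) is bounded on some nonempty open subset, then a subsequence of \(\lambda_nf_n\) is an analytic sequence on the whole product.
\end{lemma}

\begin{proof}
Near a given point write \(F=\sum F_\alpha(s)(z-z_0)^\alpha\). The germs \(F_\alpha\) generate an ideal with finitely many generators \(F_{\alpha_i}\). By Krull's intersection theorem, \(F=\sum_iF_{\alpha_i}(s)H_i(z,s)\) with \(H_i\) analytic. Let \(d_n=\max_i|F_{\alpha_i}(s_n)|\). The case where \(d_n=0\) infinitely often is trivial. Otherwise \(f_n/d_n\) is, along a subsequence, an analytic sequence near \(z_0\). Its limit is nonzero, since one of its Taylor coefficients has modulus one.

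Take a countable cover by such neighborhoods and a diagonal subsequence. The numbers \(d_n\) of overlapping neighborhoods are comparable. By connectedness, \(\lambda_nd_n\) is bounded for every neighborhood, and can be added to the parameters after a further extraction.
\end{proof}

From now on subsequences are taken without mention.

\subsection{Models}
The following facts about nilpotent approximation will be used, see \cite{Her}, \cite{Bel} and \cite[Appendix~B]{Jean}. Consider a bracket generating family of analytic vector fields, each with a positive integer weight. The weight of a bracket is the sum of the weights of its entries. Let \(Z_1,\dots,Z_N\) be brackets of weights \(w_1\le\dots\le w_N\) that are independent at \(x\) and have the least possible total weight. In the coordinates
\begin{equation}\label{eq-coordinates}
\Theta(\xi)=e^{\xi_NZ_N}\circ\dots\circ e^{\xi_1Z_1}(x),
\end{equation}
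a field of weight \(\nu\) has no terms of order less than \(-\nu\), and the parts of order exactly \(-\nu\) form a bracket generating family on \(\RR^N\). If all fields have weight one and the growth vector is constant near \(x\), then these parts are left-invariant fields spanning the first layer of a Carnot group.

A system is \emph{bracket generating} if the family of all the fields \(X_i(t)\) is. By analyticity one may equally use only the times in a subinterval, or the fields \(\partial_t^kX_i(0)\). For such a system, from every point there is a \emph{regular control} on \([-1,0]\), meaning one at which the endpoint map is a submersion. Indeed, Krener's argument \cite{Kre} gives times \(t_1<\dots<t_N\) such that
\[
s\mapsto e^{s_NX_{i_N}(t_N)}\circ\dots\circ e^{s_1X_{i_1}(t_1)}(x)
\]
has rank \(N\) somewhere, and controls concentrated near the times \(t_j\) approximate this map in \(C^1\). By time reversal, every point is also reached from some point by a regular control.

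\begin{definition}
A \emph{model} is a sequence of frames whose domains exhaust \((-\infty,0]\times\RR^N\), with the following properties.
\begin{enumerate}[label=(\roman*)]
\item The systems form an analytic sequence with limit \((\hX,0)\). Here \(\RR^N\) is a Carnot group \(G\), and the \(\hX_i(t)\) are left-invariant fields, polynomial in \(t\), that span the first layer as \(i\) and \(t\) vary.
\item The functions \(V(0,\cdot)\) tend to zero locally uniformly.
\item The measure of \(\good\) in every bounded set tends to zero.
\end{enumerate}
The \emph{dimension} of the model is the homogeneous dimension of \(G\).
\end{definition}

\begin{lemma}\label{lem-model}
\begin{enumerate}[label=(\roman*)]
\item If \(M\setminus\good\) has positive measure, then a model exists.
\item Let \(U\) be a ball. Suppose that the systems of a sequence of frames form an analytic sequence on \([-1,0]\times U\), that the functions \(V(0,\cdot)\) are uniformly bounded on \(U\), and that \(|\good\cap U|\to0\). Suppose that the limit fields are bracket generating and homogeneous of order \(-1\) for weights with sum \(Q'\). Then there is a model of dimension at most \(Q'\).
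\end{enumerate}
\end{lemma}

\begin{proof}
In case (ii), let \(X\) denote the limit fields and pick \(x\in U\). In case (i), use the constant sequence and a density point \(x\) of \(M\setminus\good\) for the metric \(d\). Such a point exists since the volume is locally doubling \cite{NSW}.

Give \(\partial_t^kX_i(0)\) the weight \(1+3k\) and take the coordinates \eqref{eq-coordinates} at \(x\). Dilate by \(\delta_\lambda\) and scale with \(\tau=\lambda^3\) and \(h=\lambda^{-1}\). The new fields \(\lambda\delta_\lambda^*X(\lambda^3t)\) converge as \(\lambda\to0\) to bracket generating fields \(X^0(t)\) that are polynomial in \(t\). The functions \(a\) and \(V\) are multiplied by \(\lambda^2\) and \(\lambda\). Apply this to the \(n\)-th frame, with \(\lambda_n\to0\) slowly. The systems then converge to \((X^0,0)\), and they form an analytic sequence by Lemma~\ref{lem-division}. Properties (ii) and (iii) of a model hold, where in case (i) the latter uses the ball-box theorem.

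Next give all \(X^0_i(t)\) weight one and choose a point near which their growth vector is constant. Dilate there by \(\delta_{\rho_n}\) and scale with \(\tau=1\) and \(h=\rho_n^2\), where \(\rho_n\to0\) slowly. This gives a model.

Its dimension \(Q\) is the total length of \(N\) brackets of the fields \(\partial_t^kX_i^0(0)\) whose determinant is not identically zero. That determinant is the leading term of the determinant of the same brackets of the fields \(\partial_t^kX_i(0)\). In case (ii), the latter is therefore a nonzero homogeneous polynomial of degree \(Q'-Q\) in the original coordinates. Hence \(Q\le Q'\).
\end{proof}

\section{Calibrated curves in a minimal model}\label{sec-model}

The goal of this section and the next is to show that no model exists. Suppose otherwise, and fix a model of least dimension \(Q\). Its \(n\)-th frame is called the \emph{base frame}, and the index \(n\) is usually omitted.

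Choose brackets \(Z_1,\dots,Z_N\) of the fields \(\hX_i(t)\), \(t\in[-1,0]\), that form a graded basis, and use \eqref{eq-coordinates} as coordinates on \(G\). Lebesgue measure \(\Leb\) is then a Haar measure. Let \(\norm\xi\) be a Carnot--Carath\'eodory distance from the identity, with open balls \(B_R\). Write \(\xi^{[1]}\) for the first layer coordinates, and set
\[
\ell_q(\xi)=q\cdot\xi^{[1]},\qquad \UU=\{t\mapsto\hX(t)\ell_q\}.
\]
Thus \(\UU\) is a finite dimensional space of polynomial controls, parametrized injectively by \(q\). Let \(\PP\) be the space of polynomials of weighted degree at most 2. The degree 2 part of \(P\in\PP\) is denoted by \(P^{(2)}\), and \(|P^{(2)}|\) is the supremum of its modulus on \(B_2\). Left translations do not change \(P^{(2)}\).

The construction depends on a small parameter \(\eps>0\), and \(n\) is large depending on \(\eps\). The symbol \(o(1)\) denotes a quantity that tends to zero as \(n\to\infty\) for fixed \(\eps\). The symbol \(o_*(1)\) denotes one that tends to zero when first \(n\to\infty\) and then \(\eps\to0\). Both are uniform in all points and scales. Implicit constants are independent of \(\eps\) and \(n\).

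\subsection{The stopping time}\label{ssec-stopping}
For \(x\in\overline{B_1}\), \(q=o(1)\) and \(0<\rho\le1\), define a frame \([x,q,\rho]\) as follows. Recenter the base frame along the normal curve ending at \(x\) with covector \(d\ell_q\), using \(\psi=\ell_q-\ell_q(x)+V(0,x)\). This curve is the \emph{reference curve}. Form the brackets \(Z_j\) from the recentered fields and take the coordinates \(\Theta\) of \eqref{eq-coordinates} at \(x\). Finally dilate by \(\delta_\rho\) and scale with \(\tau=1\) and \(h=\rho^2\). The resulting chart is \(\Psi(t,\xi)=F_t\Theta\delta_\rho\xi\).

The brackets \(Z_j\) need not have least total length for the recentered fields, so terms of order less than \(-1\) may occur. The \emph{defect} \(D(x,q,\rho)\) is the largest modulus of their coefficients for \(t\in[-1,0]\). For \(\rho'\ge\rho\),
\begin{equation}\label{eq-defect}
D(x,q,\rho')\le(\rho/\rho')D(x,q,\rho).
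\end{equation}

\begin{lemma}\label{lem-frames}
Suppose that \(D(x,q,\rho)\lesssim\eps\). The following hold in \(C^\infty_{loc}\) on \((-\infty,0]\times\RR^N\).
\begin{enumerate}[label=(\roman*)]
\item The system of \([x,q,\rho]\) is \((\hX+E,0)+o(1)\), where \(E=O(\eps)\) consists of the terms of order less than \(-1\). The Jacobian of \(\Psi(t,\cdot)\) is \(\rho^Q(1+o(1))\). Any sequence of such systems with \(n\to\infty\) has an analytic subsequence.
\item Let \(x'=\Psi(0,\xi')\) and \(q'=q+\rho q_*=o(1)\), with \(\xi'\) and \(q_*\) bounded. Then the transition maps between \([x',q',\rho]\) and \([x,q,\rho]\) are bounded. In the latter frame, the reference curve of the former has control \(\hX\ell_{q_*}+o(1)\), and the two value functions at time \(0\) differ by \(\ell_{q_*}+o(1)\) and a constant. If \(q_*=o_*(1)\), the transition is the left translation by \(\xi'\) up to \(o_*(1)\).
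\end{enumerate}
Moreover, on bounded time intervals and for \(\norm\xi\le1/\rho\), one has \(|X_i\xi_j|\lesssim(1+\norm\xi)^{w_j-1}\) and \(|a|\le o(1)\norm\xi\).
\end{lemma}

\begin{proof}
For \(\rho=1\) the system tends to \((\hX,0)\), and \(\Psi\) tends to the left translation by \(x\). Passing to scale \(\rho\) multiplies a term of order \(j\) by \(\rho^{1+j}\). It replaces \(a\) by \(a\circ\delta_\rho/\rho\), where \(a(t,0)=0\).

Along any convergent sequence of parameters \((x,q)\), each coefficient of \(E\) is a multiple of an analytic sequence of functions of \(t\). Divide it by its supremum on \([-1,0]\) and apply Lemma~\ref{lem-division}. This shows that its \(C^m\) norm on any bounded interval is at most a constant times that supremum. Claim (i) and the final bounds follow, with analyticity of the rescaled sequence again given by Lemma~\ref{lem-division}.

The frame \([x',q',\rho]\) is obtained from \([x,q,\rho]\) by recentering along a normal curve, with \(\psi\) equal to \(\ell_{q_*}+o(1)\) up to a constant, and then taking the coordinates \eqref{eq-coordinates}. Since \(E\) has no first layer component, the normal curves of \((\hX+E,0)\) with covector \(d\ell_{q_*}\) have control \(\hX\ell_{q_*}\). All the flows involved for this system are triangular and polynomial, hence globally defined. Claim (ii) follows by continuous dependence.
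\end{proof}

Call \([x,q,\rho]\) \emph{admissible} if its defect is at most \(\eps\) and its value function satisfies \(|V(0,\cdot)|\le\eps\) on \(B_2\). Choose \(\rho_0=o(1)\) tending to zero so slowly that in the base frame
\begin{equation}\label{eq-top}
\sup_{B_4}|V(0,\cdot)|=o(1)\rho_0^2,\qquad \sup_xD(x,0,\rho_0)=o(1).
\end{equation}
Set \(\rho_k=10^{-k}\rho_0\) for all integers \(k\) with \(\rho_k\le1\).

\begin{definition}
Define compact sets \(\Omega_k\) and parameters \(q_k(x)\), \(x\in\Omega_k\), recursively. For \(k\le1\) let \(\Omega_k=\overline{B_1}\) and \(q_k=0\). A pair \(K=(x,k)\) with \(x\in\Omega_k\) is a \emph{node} of \emph{level} \(k\) and \emph{center} \(x\). Its frame is \([x,q_k(x),\rho_k]\), with chart \(\Psi_K\). Set \(|K|=\rho_k^Q\) and
\[
B_K(R)=\Psi_K(0,B_R),\qquad T_K(R)=\{(t,\Psi_K(t,\xi)):-3\le t\le0,\ \xi\in B_R\}.
\]
The \emph{ancestors} of \(K\) are the nodes \((x,j)\) with \(j\le k\).

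For \(k\ge1\), the node \(K\) \emph{fails} if there is no \(q\) with \(|q-q_k(x)|\le\sqrt\eps\rho_k\) such that \([x,q,\rho_{k+1}]\) is admissible. The set \(\Omega_{k+1}\) is obtained from \(\Omega_k\) by removing \(B_K(1)\) for every failing node \(K\) of level \(k\). For each remaining \(x\), choose such a \(q\) as \(q_{k+1}(x)\).
\end{definition}

\begin{lemma}\label{lem-nodes}
Let \(K=(x,k)\) be a node.
\begin{enumerate}[label=(\roman*)]
\item For \(j\le k\), one has \(|q_k(x)-q_j(x)|\lesssim\eps\rho_j\). In the frame of \(K\),
\begin{equation}\label{eq-growth}
|V(0,\xi)|\lesssim\eps(1+\norm\xi)^2
\end{equation}
as long as \(\rho_k\norm\xi\) is less than a fixed constant.
\item If \(K'=(x',k')\) has \(k'\ge k\) and \(T_{K'}(200)\) meets \(T_K(200)\), then \(x'\in B_K(500)\) and \(|q_{k'}(x')-q_k(x)|\lesssim\sqrt\eps\rho_k\).
\item Every point of \(\bigcap_k\Omega_k\) is good.
\end{enumerate}
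\end{lemma}

\begin{proof}
(i) The value functions of \([x,q_j,\rho_j]\) and \([x,q_{j+1},\rho_j]\) are both \(O(\eps)\) on \(B_{1/5}\). By Lemma~\ref{lem-frames}(ii), \(|q_{j+1}-q_j|\lesssim\eps\rho_j\), and the first claim follows by summing. By the same lemma, the value function of \([x,q_k,\rho_j]\) is \(O(\eps)\) on \(B_1\) for every \(j\le k\). This is \eqref{eq-growth}.

(ii) The two centers are \(o(1)\)-close in the base frame. Write \(x'=\Psi_K(0,\xi')\) and \(\sigma=\rho_k\max(1,\norm{\xi'})\), and let \(q,q'\) be the two parameters. Apply Lemma~\ref{lem-gronwall} with \(\kappa\simeq\eps\) to a calibrated curve ending at \(x'\), once in \([x,q,\sigma]\) and once in \([x',q',\sigma]\). It follows that the two reference controls differ by \(O(\sqrt\eps\sigma)\) in the base frame. The reference control, as a function of \((x,q)\), converges in \(C^1\) to \(\hX\ell_q\). As \(|x-x'|\lesssim\sigma\), this gives \(|q-q'|\lesssim\sqrt\eps\sigma\). The transition at scale \(\sigma\) is then a left translation up to \(o_*(1)\), so the tubes can meet only if \(\sigma<500\rho_k\).

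(iii) Let \(q=\lim q_k(x)\). By \eqref{eq-defect} the frame \([x,q,1]\) has zero defect, and by \eqref{eq-growth} it satisfies \(|V(0,\xi)|\lesssim\eps\norm\xi^2\) near \(0\). Lemma~\ref{lem-criterion} applies.
\end{proof}

By (ii), in the frame of \(K\) every nearby tube of the same or a deeper level is, up to \(o_*(1)\), the product of \([-3,0]\) and a ball of \(G\). Hence the triangle inequality, doubling, and Vitali's covering argument are available for tubes. Large radii are reduced to bounded ones by passing to ancestors.

By (iii), there is a level \(k_n\) with
\begin{equation}\label{eq-last}
|\Omega_{k_n}|=o(1).
\end{equation}
All nodes of deeper levels are discarded.

Let \(\NN_k\) be a maximal family of nodes of level \(k\) with disjoint balls \(B_K(1/2)\). Its tubes of any fixed radius have bounded overlap. The unit tube of every node of level \(k\) is contained in \(T_K(3)\) for some \(K\in\NN_k\). Choose smooth functions \(\chi_K\ge0\), supported in \(T_K(4)\) and bounded in \(C^\infty\) in the frame of \(K\), such that \(\chi_k=\sum_{K\in\NN_k}\chi_K\) is at most one and equals one on the tubes \(T_K(3)\). Then \(\chi_k=1\) near the support of \(\chi_{k+1}\). For \(k\ge1\) and \(K\in\NN_k\), set
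\[
\omega_K=\chi_K(1-\chi_{k+1}),
\]
so that \(\sum\omega_K=\chi_1\). The node \(K\) is \emph{terminal} if \(\omega_K\not\equiv0\). If the supports of two of the functions \(\omega_K\) meet, their levels differ by at most one. If the support of \(\omega_{K'}\) meets \(T_K(R)\), then \(\rho_{k'}\lesssim_R\rho_k\).

A terminal node \(K\) has a point in \(T_K(4)\) outside all unit tubes of level \(k+1\). On the tube of radius \(1/50\) around this point in the frame of \(K\), one has \(\chi_{k-1}-\chi_{k+2}=1\). These differences sum to at most 3 over all \(k\). Therefore, for any measurable set \(A\),
\begin{equation}\label{eq-packing}
\sum\{|K|:K\text{ terminal},\ T_K(5)\subset A\}\lesssim|A|.
\end{equation}
For a finite measure \(\mu\) on \([-3,0]\times\RR^N\), let \(\mu^*(K)\) be the maximum of \(\mu(T_{K^*}(1))/|K^*|\) over the ancestors \(K^*\) of \(K\). Vitali's argument and \eqref{eq-packing} give
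\begin{equation}\label{eq-maximal}
\sum\{|K|:K\text{ terminal},\ \mu^*(K)>\lambda\}\lesssim\norm\mu/\lambda.
\end{equation}
When \(\mu\) is \(N\)-dimensional Lebesgue measure on \(\{0\}\times(\good\cap B_3)\), write \(\dens(K)=\mu^*(K)\). This measure has mass \(o(1)\).

\subsection{Rigidity of limits}\label{ssec-rigidity}
\begin{definition}
Fix \(\eps\). A sequence of frames \([x,q,\rho]\) with \(n\to\infty\) is \emph{clean} if \(\rho\to0\), the defects are \(O(\eps)\), the bound \eqref{eq-growth} holds, and the measure of \(\good\) in every bounded set of these frames tends to zero. It is \emph{normalized} if the defects tend to zero.
\end{definition}

Nodes of positive level with \(\dens(K)\to0\) give clean sequences. Along a clean sequence the systems converge to some \((\hX+E,0)\). The value functions \(\Gamma\)-converge to a lower semicontinuous function \(W\) on \((-\infty,0]\times G\), which may take the value \(+\infty\) for \(t<0\). The function \(W\) is dominated and satisfies \eqref{eq-growth}. Since \(V(0,\cdot)\le V(t,\cdot)\), the function \(W(0,\cdot)\) is also the \(\Gamma\)-limit of the functions \(V(0,\cdot)\).

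Suppose that \(\xi_n\to\xi\) and \(V(0,\xi_n)\to W(0,\xi)\). By Lemma~\ref{lem-gronwall}, calibrated curves ending at \(\xi_n\) converge to a curve \(\gamma\), and their controls \(v_n\) converge weakly to \(v\). Moreover,
\begin{equation}\label{eq-limit-calibrated}
\limsup\frac12\int_t^0|v_n|^2\le W(0,\xi)-W(t,\gamma(t))\le\frac12\int_t^0|v|^2.
\end{equation}
So \(\gamma\) is calibrated for \(W\), and the controls converge strongly in \(L^2_{loc}\).

The minimality of \(Q\) is used only in the following proposition.

\begin{proposition}\label{prop-rigid}
Let \(W\) be the limit of a clean sequence \([x,q,\rho]\), and let \(y\) be a proximal point of \(W(0,\cdot)\). Then the calibrated curve ending at \(y\) has control \(\hX\ell_{q_*}\in\UU\) for some \(q_*\), and the defects of the frames \([x,q+\rho q_*,\rho]\) tend to zero.
\end{proposition}

\begin{proof}
Let \(\psi\) touch \(W(0,\cdot)\) from below at \(y\). The calibrated curve is normal, so its control \(u\) is analytic. Recenter the limit system by \((u,\psi)\), and call the new fields \(X'\). The flow of \(u\cdot(\hX+E)\) has components \(\xi_j+(\text{terms of weighted degree less than }w_j)\). Hence \(X'\) is again \(\hX\) plus terms of order less than \(-1\). In particular, the brackets \(Z_j\) formed from \(X'\) are independent everywhere, and have total length \(Q\).

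Let \(Q'\le Q\) be the least total length of \(N\) brackets of the fields \(X_i'(t)\) that are independent at \(y\). Take the corresponding coordinates \eqref{eq-coordinates}, dilate by \(\delta_\lambda\), and scale with \(\tau=1\) and \(h=\lambda^2\). As \(\lambda\to0\), the fields converge to homogeneous bracket generating fields. The functions \(a\) converge too, because they vanish along the recentered curve. In these frames \(W(-1,0)=0\), and \(W(0,\cdot)\ge0\) on any given bounded set once \(\lambda\) is small.

A regular control of the homogeneous system gives a ball \(U\) with the following property: every nearby system joins every point near \((-1,0)\) to all of \(\{0\}\times U\) at bounded cost. Apply the same operations to the frames of the clean sequence. For each small \(\lambda\) and all large \(n\), \(\Gamma\)-convergence and \eqref{eq-dominated} give \(-1\le V(0,\cdot)\le C\) on \(U\), with \(C\) independent of \(\lambda\). Now let \(\lambda_n\to0\) slowly. By Lemmas~\ref{lem-division} and \ref{lem-model}(ii), there is a model of dimension at most \(Q'\). Hence \(Q'=Q\).

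The brackets \(Z_j\) thus have least total length at \(y\). So the span of the vectors \(X_i'(t,y)\) is the span of the vectors \(Z_j(y)\) of length one, which projects isomorphically onto the first layer. On this span \(d\psi(y)\) agrees with some \(d\ell_{q_*}\). By \eqref{eq-normal}, \(u=X'\ell_{q_*}=\hX\ell_{q_*}\).

The coordinates \eqref{eq-coordinates} defined by the \(Z_j\) at \(y\) have the same triangular form as the flow. They therefore turn \(X'\) into \(\hX\) plus terms of order less than \(-1\), and these terms vanish because the total length is least. By left invariance the same holds for the coordinates based at any other point, in particular at the origin. The resulting fields are the limits of those of \([x,q+\rho q_*,\rho]\).
\end{proof}

Minimizing \(W(0,\xi)+C\eps|\xi|^2\) on \(B_1\), where \(|\xi|\) is the Euclidean norm, gives a proximal covector of size \(O(\eps)\). By \eqref{eq-normal}, its \(q_*\) is \(O(\eps)\). Hence \emph{every clean sequence can be normalized by changing \(q\) by \(O(\eps\rho)\)}. The bound \eqref{eq-growth} persists by Lemma~\ref{lem-frames}(ii), applied at each larger scale.

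\begin{lemma}\label{lem-uniform}
Along a normalized clean sequence, \(V(0,\cdot)\to W(0,\cdot)\) locally uniformly. In particular, every limit of calibrated curves with bounded endpoints at time \(0\) is calibrated.
\end{lemma}

\begin{proof}
It suffices to prove that \(\limsup V(0,y_n)\le W(0,y)\) whenever \(y_n\to y\). The second claim then follows from \eqref{eq-limit-calibrated}.

Give \(\partial_t^k\hX_i(0)\) the weight \(2+3k\), and take the coordinates \eqref{eq-coordinates} at \(y\), with dilations \(\delta'_\lambda\). Scale with \(\tau=\lambda^3\) and \(h=\lambda\). The fields \(X^\lambda=\lambda^2(\delta_\lambda')^*\hX(\lambda^3t)\) converge to bracket generating fields \(X^0\). Let \(w\) be a \(\Gamma\)-limit of the locally bounded functions \(w_\lambda=W(0,\delta_\lambda'\,\cdot)\) as \(\lambda\to0\).

Let \(p\) be a proximal covector of \(w_\lambda\) at a point \(z\) of a bounded set. By Proposition~\ref{prop-rigid} and Lemma~\ref{lem-gronwall}, the control \(u\) of the corresponding calibrated curve lies in a bounded subset of \(\UU\). The rescaled control is \(O(\lambda)\), so the rescaled flow \(F_t\) tends to the identity. Equation~\eqref{eq-normal} becomes
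\[
p\cdot(F_t^*X^\lambda)(t,z)=\lambda^2u(\lambda^3t).
\]
Every proximal covector of \(w\) is a limit of such covectors, so it annihilates all the fields \(X_i^0(t)\). A lower semicontinuous function whose proximal covectors annihilate a smooth field is constant on the integral curves of that field \cite[Section~4.6]{CLSW}. By Chow's theorem \(w\) is constant, and \(w\equiv w(0)\le W(0,y)\).

Choose a point \(z\) from which a regular control of \(X^0\) reaches the origin. Choose proximal points \(z_\lambda\to z\) of \(w_\lambda\) with \(w_\lambda(z_\lambda)\to w(z)\). At rescaled time \(-1\), their calibrated curves are at points tending to \(z\), where \(W\le w_\lambda(z_\lambda)\). From there a whole neighborhood of \(y\) is reached at unscaled cost \(O(\lambda)\). For fixed \(\lambda\) this is stable under perturbations of the initial point and of the system. Thus \(\limsup V(0,y_n)\le w_\lambda(z_\lambda)+O(\lambda)\), and the claim follows as \(\lambda\to0\).
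\end{proof}

\subsection{An almost volume preserving flow}\label{ssec-flow}
Fix \(\Lambda\ge3\). A curve on \([-\Lambda,0]\) is \emph{\(\eta\)-straight at} a node \(K\) if, in the frame of \(K\), it is uniformly \(\eta\)-close to a calibrated curve whose control is \(\eta\)-close to \(\UU\) in \(L^2(-\Lambda-1,0)\). By Lemma~\ref{lem-frames}(ii), such a curve with bounded endpoint is \((C\eta+o(1))\)-straight at nearby nodes of comparable or larger scale.

\begin{lemma}\label{lem-local-flow}
For all \(R,\eta>0\) there is \(\kappa>0\) such that the following holds for large \(n\). Let \(K\) be a node of positive level with \(\dens(K)\le\kappa\). Then there is a measurable family of curves \(\Phi_t(y)\) in the base frame, defined for \(t\in[-\Lambda,0]\) and almost every \(y\in B_K(R)\), such that:
\begin{enumerate}[label=(\roman*)]
\item each curve is \(\eta\)-straight at \(K\), and \(\Phi_0(y)=y\);
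\item each map \(\Phi_t\) is injective;
\item for measurable \(A\), the measure \(|\Phi_t(A)|\) is between \(1-\eta\) and \(1+\eta\) times \(\int_A|J(t,y)|\,dy\). Here \(J(\cdot,y)\) is a polynomial with \(J(0,y)=1\), whose degree is bounded in terms of the model.
\end{enumerate}
\end{lemma}

\begin{proof}
Arguing by contradiction, it suffices to construct \(\Phi\) for large \(n\) along a clean sequence. The sequence may be normalized. Let \(W\) be its limit, and for small \(\alpha>0\) set
\[
W_\alpha(t,y)=\inf_{g\in G}\Big(W(t,gy)+|g|^2/\alpha\Big).
\]
By left invariance \(W_\alpha\) is dominated. By \eqref{eq-growth}, the infimum at \(t=0\) is attained, and the minimizing \(g\) tends to the identity as \(\alpha\to0\), locally uniformly in \(y\). The function \(W_\alpha(0,\cdot)\) is locally semiconcave in the Euclidean sense.

For a minimizing \(g\), the point \(gy\) is proximal for \(W(0,\cdot)\). Let \(\gamma\) be its calibrated curve, and put \(\Phi_t(y)=g^{-1}\gamma(t)\) for all \(t\le0\). This curve is calibrated for \(W_\alpha\). By Proposition~\ref{prop-rigid}, its control is \(\hX\ell_{q(y)}\) for some \(q(y)\).

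By Alexandrov's theorem, almost every \(y\) is a proximal point of \(W_\alpha(0,\cdot)\). For such \(y\), the curve \(\Phi_t(y)\) is the only \(W_\alpha\)-calibrated curve ending at \(y\). Suppose that \(\Phi_t(y)=\Phi_t(y')\). Following the second curve until time \(t\), and the first one afterwards, gives a calibrated curve ending at \(y\). So the two curves agree before time \(t\). They are polynomial, hence \(y=y'\).

The Hamiltonian equations express the Taylor coefficients of the control, and therefore \(q(y)\), as polynomials in \(y\) and \(dW_\alpha(0,y)\). Thus, outside a null set, \(q\) is Lipschitz on each of countably many measurable pieces. Since \(\Phi_t(y)\) is a fixed polynomial in \((t,y,q(y))\), its approximate Jacobian \(J(t,y)\) is a polynomial in \(t\) of bounded degree. The area formula gives \(|\Phi_t(A)|=\int_A|J|\).

For bounded \(y\), the curves \(\gamma\) form a precompact family. Each is a limit of calibrated curves of the sequence, with strong convergence of the controls. Fix \(\alpha\) small and transfer \(\Phi\) to the base frame by the chart \(\Psi\). For large \(n\) this gives (i), (ii) and (iii).
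\end{proof}

The local flows will now be assembled. For \(y\in B_1\), let \(k(y)\) be the largest \(k\) with \(\chi_k(0,y)>0\). Choose measurably a node \(K(y)\in\NN_{k(y)}\) with \(\chi_{K(y)}(0,y)>0\). This node is terminal. Make \(\bigcup_k\NN_k\) into a graph by joining two nodes when their levels differ by at most one and their balls \(B_K(5)\) meet.

\begin{lemma}\label{lem-separation}
There are \(R,\eta,\kappa>0\), depending on \(\Lambda\) and \(\eps\), such that the following holds for large \(n\). Let two curves end at \(y\) and \(y'\), and be \(\eta\)-straight at \(K(y)\) and \(K(y')\) respectively. Suppose that both nodes have \(\dens\le\kappa\), and that the curves meet at some time \(t\in[-\Lambda,0]\). Then the graph distance between the two nodes is at most \(R\).
\end{lemma}

\begin{proof}
Otherwise there are counterexamples with \(\eta,\kappa\to0\) and graph distance tending to infinity. Write \(K(y')=(x',k')\) and assume that \(k'\ge k(y)\). Let \((x',j)\) be the deepest ancestor of \(K(y')\) whose unit ball contains \(y\). The curves move by \(o(1)\) in the base frame, so this ancestor exists and \(\rho_j\to0\). Since \(\chi_j(0,y)=1\), one has \(j\le k(y)\). The graph distance is \(O(1+k'-j)\), so \(k'-j\to\infty\).

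The frames \([x',q_{k'}(x'),\rho_j]\) form a clean sequence, which is normalized by \eqref{eq-defect}. By \eqref{eq-growth}, its limit satisfies \(|W(0,\xi)|\lesssim\eps\norm\xi^2\). By Lemma~\ref{lem-uniform}, both curves converge to calibrated curves. The curve ending at \(y'\) converges to the constant curve \(0\). The other converges to a curve \(\gamma\) on \([-\Lambda-1,0]\) with control in \(\UU\), and \(\gamma(0)\ne0\) by the choice of \(j\).

However, \(\gamma(t)=0\) for some \(t\ge-\Lambda\). Following \(\gamma\) until time \(t\) and then staying at \(0\) gives a calibrated curve ending at \(0\). Its control vanishes by Lemma~\ref{lem-gronwall} with \(\rho\to0\). So the polynomial control of \(\gamma\) vanishes identically and \(\gamma\equiv0\), a contradiction.
\end{proof}

\begin{proposition}\label{prop-flow}
There are a set \(A\subset B_1\) and a measurable family of curves \(\Phi_t(y)\), \(t\in[-3,0]\), \(y\in A\), with the following properties. Each curve ends at \(y\), and is \(o(1)\)-close in the frame of \(K(y)\) to a calibrated curve. In total variation,
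\[
\sup_{-3\le t\le0}\big\lVert(\Phi_t)_\#(\Leb|_A)-\Leb|_{B_1}\big\rVert=o(1).
\]
\end{proposition}

\begin{proof}
Fix \(\Lambda\), and let \(R\) be given by Lemma~\ref{lem-separation}. Give each vertex \(K\) the mass \(m(K)=|\{y:K(y)=K\}|\lesssim|K|\). By \eqref{eq-maximal}, after discarding mass \(o(1)\), all vertices of positive mass have \(\dens=o(1)\). The first step is to find well separated clusters of bounded diameter that carry most of the mass. This is a metric sparsification argument, compare \cite{CTWY}.

Let \(L\) be a large multiple of \(R\). For \(j\) divisible by \(L\) and \(K^*\in\NN_j\), let \(U\) be the set of vertices with level in \([j+L,j+2L)\) and center in \(B_{K^*}(3)\). These sets have diameter \(O(L)\) and cover the vertices of positive level. The \(i\)-th step of a path starting in \(U\) has size \(O(\rho_{j+L-i})\). By induction on \(i\), the \(L\)-neighborhood of \(U\) consists of vertices with level in \([j,j+3L)\) and center in \(B_{K^*}(50)\). These neighborhoods therefore have multiplicity at most some \(C_0\) independent of \(L\).

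Choose \(L\) with \((1+1/\Lambda)^{L/R}>C_0\). Some \(U\) of positive mass has an \(L\)-neighborhood of mass at most \(C_0m(U)\). Hence one of the \(iR\)-neighborhoods of \(U\), \(0\le i<L/R\), gains a factor at most \(1+1/\Lambda\) in mass when enlarged by \(R\). Keep its vertices of positive mass as a cluster, set the mass to zero on the enlarged set, and repeat. The resulting clusters have diameter \(O(L)\) and are more than \(R\) apart. The mass lost is \(O(1/\Lambda)\).

Apply Lemma~\ref{lem-local-flow} at one vertex of each cluster, with a radius large enough to cover all \(y\) for which \(K(y)\) is in the cluster. Given \(\eta>0\), the accuracy can be chosen so that each curve is \(\eta\)-straight at its own node \(K(y)\). This defines \(\Phi\) on a set \(A\) with \(|B_1\setminus A|\lesssim1/\Lambda+o(1)\). For small \(\eta\), Lemma~\ref{lem-separation} shows that \(\Phi_t\) is injective on all of \(A\) for \(t\in[-\Lambda,0]\).

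The image of \(\Phi_t\) lies in \(B_{1+o(1)}\), so \(\int_A|J(t,y)|\,dy\lesssim1\), with a constant independent of \(\Lambda\). A polynomial \(J\) of bounded degree with \(J(0)=1\) satisfies
\[
\sup_{[-3,0]}|J-1|\le3\sup_{[-\Lambda,0]}|J'|\lesssim\Lambda^{-2}\int_{-\Lambda}^0|J|.
\]
Therefore \(\int_A\sup_{[-3,0]}|J-1|\lesssim1/\Lambda\), and the total variation in the statement is \(O(1/\Lambda+\eta)+o(1)\). Let \(\Lambda\to\infty\) and \(\eta\to0\) slowly with \(n\).
\end{proof}

\subsection{Harmonic approximation}\label{ssec-harmonic}
The tubes \(T_K(\rho_0^{-1/2})\) of all terminal nodes lie in \([-3,0]\times B_{1+s}\) for some \(s=o(1)\). By Proposition~\ref{prop-flow}, the measure
\[
\mu=\big|(\Phi_t)_\#(\Leb|_A)-\Leb|_{B_{1+s}}\big|\,dt
\]
has mass \(o(1)\). By \eqref{eq-maximal}, there is a threshold \(\lambda=o(1)\) such that the terminal nodes with \(\mu^*(K)+\dens(K)>\lambda\) have \(\sum|K|=o(1)\). The other terminal nodes are called \emph{typical}.

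Write \(\hat\Delta_t=\sum_i\hX_i(t)^2\). The operator \(\partial_t-\hat\Delta_t\) satisfies H\"ormander's condition, and \(\Delta_G=\int_{-1}^0\hat\Delta_t\,dt\) is a sub-Laplacian on \(G\).

\begin{lemma}\label{lem-smooth}
Let \(W\) be the limit of the normalized frames of a sequence of typical nodes. On \((-3,0)\times G\), the function \(W\) agrees almost everywhere with a smooth function satisfying
\[
|W|\lesssim\eps(1+\norm\xi)^2,\qquad\partial_tW+\tfrac12|\hX W|^2=0,\qquad\hat\Delta_tW=0.
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem-gronwall}, the curve \(\Phi_t(y)\) moves by \(o_*(1)\) in the frame of \(K(y)\). Also \(y\) lies outside all unit balls of level \(k(y)+1\). So if the curve meets \(T_K(R)\), then \(\rho_{k(y)}\lesssim_R\rho_k\) and \(y\) is bounded in the frame of \(K\). Thus the distributions of the curves in these frames converge to a locally finite measure \(\pi\) on curves \([-3,0]\to G\). By Lemma~\ref{lem-uniform}, \(\pi\) is concentrated on calibrated curves. Since \(\mu^*(K)\to0\), all its time marginals equal \(\Leb\).

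Along these curves, \(W(0,\gamma(t))\le W(t,\gamma(t))\le W(0,\gamma(0))\). Their controls have norm \(O(\sqrt\eps(1+\norm{\gamma(0)}))\). This gives the growth bound almost everywhere.

Let \(m\) and \(e\) be the conditional means of \(v(t)\) and \(|v(t)|^2\) given \(\gamma(t)=\xi\), so that \(e\ge|m|^2\). Along a calibrated curve, \(W\) increases at the rate \(\frac12|v|^2\). Hence, in distributions,
\begin{equation}\label{eq-continuity}
\sum_i\hX_im_i=0,\qquad\partial_tW+\sum_i\hX_i(Wm_i)=\tfrac12e.
\end{equation}
Let \(W^s\) be a mollification of \(W\) by left translations, an operation that commutes with the fields \(\hX_i\). By \eqref{eq-continuity}, \(\partial_tW^s\) is locally integrable. Domination gives \(\partial_tW^s+v\cdot\hX W^s\le\frac12|v|^2\) for all constant \(v\). Therefore
\[
H^s:=\partial_tW^s+\tfrac12|\hX W^s|^2\le0.
\]
For a test function \(\zeta\ge0\), the identities \eqref{eq-continuity} give, as \(s\to0\),
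\begin{align*}
\iint\zeta\Big(H^s-\tfrac12|m-\hX W^s|^2+\tfrac12|m|^2\Big)
&=\iint\zeta\,(\partial_tW^s+m\cdot\hX W^s)\\
&=-\iint W^s(\partial_t\zeta+m\cdot\hX\zeta)\longrightarrow\frac12\iint\zeta e.
\end{align*}
Since \(e\ge|m|^2\), it follows that \(H^s\to0\) in \(L^1_{loc}\) and \(\hX W^s\to m\) in \(L^2_{loc}\). This proves both equations in distributions. In particular \(\hat\Delta_tW^s=0\), so
\[
(\partial_t-\hat\Delta_t)e^{-W^s/2}=-\tfrac12e^{-W^s/2}H^s\to0.
\]
Thus \(e^{-W/2}\) solves a hypoelliptic equation and is smooth.
\end{proof}

Let \(\FF\) be the set of nodes \(K\in\NN_k\), \(1\le k<k_n\), such that \(\chi_K(0,x)>0\) for some failing node \((x,k)\). The unit ball of a failing node contains no center of level \(k+1\). Therefore
\begin{equation}\label{eq-hole}
\chi_k=1\quad\text{and}\quad\chi_{k+1}=0\quad\text{on }T_{(x,k)}(1/2),
\end{equation}
and the nodes of \(\FF\) are terminal.

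\begin{proposition}\label{prop-harmonic}
For every typical node \(K\) there is \(P_K\in\PP\) of size \(O(\eps)\), with \(\hat\Delta_tP_K=0\) for all \(t\), such that in the frame of \(K\)
\[
\sup_{B_{100}}|V(0,\cdot)-P_K|=o_*(1)\eps.
\]
If in addition \(K\in\FF\), then \(|P_K^{(2)}|\ge\eps/2\).
\end{proposition}

\begin{proof}
Consider limits \(W\) as in Lemma~\ref{lem-smooth}, with \(\eps\to0\). The functions \((1-e^{-W/2})/\eps\) are locally bounded solutions of a fixed hypoelliptic equation. So \(W/\eps\) converges in \(C^\infty_{loc}\) on \((-3,0)\times G\) to a function \(P\) of quadratic growth, with \(\partial_tP=0\) and \(\hat\Delta_tP=0\). In particular \(\Delta_GP=0\). By the Liouville theorem for sub-Laplacians \cite[Section~5.8]{BLU}, \(P\in\PP\).

For almost every \(t\) and \(\pi\)-almost every curve,
\[
W(t,\gamma(t))\le W(0,\gamma(0))\le W(t,\gamma(0)),
\]
and the curves move by \(O(\sqrt\eps)\) on bounded sets. Since \(W(0,\cdot)\) is continuous, \(W(0,\cdot)/\eps\to P\) locally uniformly. Undoing the normalization adds a linear function of size \(O(\eps)\) and changes the coordinates by \(o_*(1)\). The first claim follows by compactness and Lemma~\ref{lem-uniform}.

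Suppose now that, for a small fixed \(\eps\), there is a sequence of typical nodes \(K\in\FF\) with \(|P_K^{(2)}|<\eps/2\). The associated failing nodes \((x,k)\) give a clean sequence. By Lemma~\ref{lem-frames}(ii), its limit satisfies
\[
W(0,\cdot)=\ell_{\bar q}+P^{(2)}+O(\theta\eps)\quad\text{on }B_2,
\]
where \(\bar q=O(\eps)\), \(|P^{(2)}|\le\eps/2\), and \(\theta=o_*(1)\). Minimize \(W(0,\xi)-\ell_{\bar q}-P^{(2)}+\sqrt\theta\eps|\xi|^2\) on \(B_1\). This gives a proximal point at distance \(o_*(1)\) from the origin, whose covector has first layer part \(\bar q+o_*(1)\eps\) and size \(O(\eps)\). By \eqref{eq-normal}, the parameter of Proposition~\ref{prop-rigid} is \(q_*=\bar q+o_*(1)\eps\).

The frames \([x,q_k(x)+\rho_kq_*,\rho_{k+1}]\) then have defect \(o(1)\), and their value functions equal \(P^{(2)}+o_*(1)\eps\) on \(B_2\). So they are admissible. Since \(|q_*|\le\sqrt\eps\), this contradicts failure.
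\end{proof}

\section{A square function estimate}\label{sec-square}

The remaining task is to show that the quadratic parts \(P_K^{(2)}\) are small on average.

\begin{proposition}\label{prop-square}
The typical nodes of \(\FF\) satisfy \(\sum|P_K^{(2)}|^2|K|=o_*(1)\eps^2\).
\end{proposition}

This is an analogue of the \(L^2\) bound for the Hessian in terms of the Laplacian. It needs a direct proof, because the shapes of the tubes depend on the value function. In this section time ranges over \([-1,0]\), and \(\Delta=\sum_iX_i(t)^2\) in the frame under consideration.

\subsection{Gluing smooth solutions}
For \(P\in\PP\) with nonconstant coefficients \(O(\eps)\), let \(\varphi_P\) be the classical solution in the base frame of
\[
\partial_t\varphi+\tfrac12|X\varphi-a|^2=0,\qquad\varphi(0,\cdot)=P.
\]
By the method of characteristics it exists on \([-1,0]\times B_3\), has uniformly bounded derivatives, and depends smoothly on \(P\).

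Under changes of frame, \(P\) and \(\varphi_P\) are transformed like value functions, and the equation is preserved. In the frame of a node \(K\), the space \(\PP\) becomes a linear space with a basis that is \(o(1)\)-close to the monomials in \(C^\infty_{loc}\). To see this, center and rescale the first layer coordinates and their products. From each second layer coordinate, subtract the affine function of the first layer coordinates that cancels its Taylor terms in \(\xi\) of weighted degree less than 2. This identification preserves \(P^{(2)}\). If \(P\) is \(O(\eps)\) in the frame of \(K\), then so is \(\varphi_P\) in \(C^\infty_{loc}\), with Lipschitz dependence on \(P\) in that frame.

Use this identification to regard each \(P_K\) of Proposition~\ref{prop-harmonic} as a polynomial in the base frame. For the other terminal nodes, let \(P_K\) be the polynomial that is zero in the frame of \(K\). Let \(e_K\) be the sum of
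\[
\sup_{B_{100}}|V(0,\cdot)-P_K|\ \text{ in the frame of }K,\qquad\sup_{T_K(100)}|\Delta\varphi_{P_K}|\ \text{ in the base frame}.
\]
Then \(e_K\lesssim\eps\) always. For typical nodes \(e_K=o_*(1)\eps\), since \(\Delta\varphi_{P_K}=\hat\Delta_tP_K+O(\eps^2)+o(1)\). Define in the base frame
\[
\bar V=(1-\chi_1)\varphi_0+\sum_K\omega_K\varphi_{P_K},\qquad f=\Delta\bar V,\qquad g=\partial_t\bar V+\tfrac12|X\bar V-a|^2.
\]

If the supports of \(\omega_K\) and \(\omega_{K'}\) meet, then \(P_K-P_{K'}=O(e_K+e_{K'})\) in the frame of either node. At level 1, the difference between \(P_K\) and the zero polynomial is \(O(e_K)+o(1)\), by \eqref{eq-top}. Let \(e=\sum_Ke_K1_{T_K(4)}+o(1)\). On the support of \(\omega_K\), it follows that
\begin{equation}\label{eq-glued}
|f|\lesssim e,\qquad|g|\lesssim e\rho_k^2,\qquad|\bar V-V|(0,\cdot)\lesssim e\rho_k^2.
\end{equation}
Outside the support of \(\chi_1\), the same bounds hold with \(k=1\), and \(g=0\). Let \(\EE=\sum e_K^2|K|+o(1)\), with the last term large enough to absorb the \(o(1)\) errors below. By \eqref{eq-packing},
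\begin{equation}\label{eq-error}
\sup_t\int_{B_3}e^2\lesssim\EE=o_*(1)\eps^2.
\end{equation}

In the frame of any node \(K\) of positive level,
\begin{equation}\label{eq-rough}
|\bar V|+|X\bar V|+|\Delta\bar V|\lesssim\eps\quad\text{on }[-1,0]\times B_{100}.
\end{equation}
Indeed, let the support of \(\omega_{K'}\) meet this set, with \(K'=(x',k')\). Then \(\rho_{k'}\lesssim\rho_k\). In the frame \([x',q_{k'}(x'),\rho_k]\), both \(P_{K'}\) and \(V(0,\cdot)\) are \(O(\eps)\) on bounded sets. Hence \(P_{K'}\) is \(O(\eps)\) in the frame of \(K\). The derivatives of the cutoffs are estimated as in \eqref{eq-glued}.

\subsection{The Carleson estimate}
For \(K\in\NN_k\), \(k\ge1\), define in the frame of \(K\)
\[
\beta_K=\min_{P\in\PP}\norm{\bar V(0,\cdot)-P}_{L^2(B_{100})},
\]
and let \(P_K^\flat\) be the minimizer. It is \(O(\eps)\) in this frame.

H\"ormander's subelliptic estimate holds uniformly for operators \(L\), each a vector field minus a sum of squares, whose fields converge in \(C^\infty\) to those of \(\partial_t-\hat\Delta_t\), see \cite[Theorem~B.1]{CHT}. That is, there is \(\sigma\in(0,1)\), depending only on the model, such that for nested cutoffs \(\zeta_1,\zeta_2\) in space-time,
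\begin{equation}\label{eq-subelliptic}
\norm{\zeta_1u}_{H^\sigma}\lesssim\norm{\zeta_2Lu}_{H^{-\sigma}}+\norm{\zeta_2u}_{L^2}.
\end{equation}
Fix \(0\le\zeta\in C_c^\infty(B_{100})\) equal to one on \(B_{50}\). In the frame of \(K\), where \(g\) is divided by \(\rho_k^2\), set \(f_K(t)=\int\zeta f\,d\xi/\int\zeta\,d\xi\) and
\[
\alpha_K^2=\int_{-1}^0\norm{\zeta(f-f_K(t))}_{H^{-\sigma}(\RR^N)}^2\,dt+\norm{g}^2_{L^2([-1,0]\times B_{100})}+\rho_k^2.
\]

\begin{lemma}\label{lem-alpha}
\(\sum_{k\ge1}\sum_{K\in\NN_k}\alpha_K^2|K|\lesssim\EE\).
\end{lemma}

\begin{proof}
The terms \(\rho_k^2\) contribute \(O(\rho_0^2)\). By \eqref{eq-glued}, a point in the support of \(\omega_{K'}\) contributes \(e^2(\rho_{k'}/\rho_k)^4\) to the \(g\)-terms of level \(k\), and only when \(\rho_k\gtrsim\rho_{k'}\). These terms therefore sum to \(O(\EE)\).

For the first term, fix \(t\). Define operators from \(L^2\) of the base frame to \(L^2(\RR^N)\) by
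\[
A_Kf=|K|^{1/2}\langle D\rangle^{-\sigma}\big(\zeta(f\circ\Psi_K-f_K)\big),\qquad A_k=(A_K)_{K\in\NN_k},
\]
where \(\langle D\rangle^{-\sigma}\) is the Euclidean Bessel potential. Let \(F\) be supported in \(B_{100}\) in the frame of \(K\in\NN_k\), and let \(j\ge0\). Bounded overlap gives \(\norm{A_{k+j}F}\lesssim|K|^{1/2}\norm F_{L^2}\). The balls of level \(k+j\) have Euclidean diameter \(O(10^{-j})\) in this frame, and constants are annihilated. Therefore also
\[
\norm{A_{k+j}F}\lesssim|K|^{1/2}10^{-j}\norm F_{C^1}\lesssim|K|^{1/2}10^{-j}\norm F_{H^{N+1}}.
\]
Interpolation gives the bound \(|K|^{1/2}10^{-j\sigma/(N+1)}\norm F_{H^\sigma}\).

The function \(F=A_K^*h\) has \(H^\sigma\) norm \(O(|K|^{-1/2}\norm h)\). Each node of level \(k+j\) interacts with boundedly many nodes \(K\) of level \(k\). Hence \(\norm{A_{k+j}A_k^*}\lesssim10^{-j\sigma/(N+1)}\). By Schur's test, \(\sum_k\norm{A_kf}^2\lesssim\norm f_{L^2}^2\). Integrate in \(t\) and use \eqref{eq-glued} and \eqref{eq-error}.
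\end{proof}

\begin{lemma}\label{lem-beta}
\(\sum_{k\ge1}\sum_{K\in\NN_k}\beta_K^2|K|\lesssim\EE\).
\end{lemma}

\begin{proof}
The main step is the following decay estimate. There is \(C\) such that, for every \(m\ge2\), for small \(\eps\) and large \(n\),
\begin{equation}\label{eq-decay}
\beta_{K'}\le C10^{-m}\beta_K+C_m\alpha_K
\end{equation}
whenever \(K\in\NN_k\), and \(K'\in\NN_{k+m}\) has its center in \(B_K(3)\).

Suppose that \eqref{eq-decay} fails along a sequence with \(\eps\to0\), \(n\to\infty\) and \(C_m\to\infty\). Since \(\beta_{K'}\lesssim_m\beta_K\), this forces \(\alpha_K/\beta_K\to0\). Work in the frame of \(K\), with
\[
\varphi=\varphi_{P_K^\flat},\qquad w=\bar V-\varphi,\qquad b=X\varphi-a.
\]
Then \(X\to\hX\) and \(b\to0\) in \(C^\infty\), and
\begin{equation}\label{eq-transport}
\partial_tw+\big(b+\tfrac12Xw\big)\cdot Xw=g.
\end{equation}
By \eqref{eq-rough}, the transport field in \eqref{eq-transport} and its divergence tend to zero uniformly. So its flow tends to the identity, with Jacobian tending to one. In particular \(w/\beta_K\) is bounded in \(L^2([-1,0]\times B_{50})\).

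In the base frame \(\Delta\varphi\) is uniformly Lipschitz. Therefore
\[
\Delta w=(f-f_K(t))+\lambda(t)+O(\rho_k)
\]
for some function \(\lambda\). Testing against a cutoff in \(B_{50}\) gives \(\norm\lambda_{L^2}\lesssim\beta_K\). Put \(u=2(1-e^{-w/2})=w(1+O(\eps))\). By \eqref{eq-transport} and \eqref{eq-rough},
\[
(\partial_t+b\cdot X-\Delta)u=e^{-w/2}(g-\Delta w)=-\Delta w+O(|g|+\eps|w|).
\]
The right side is \(O(\beta_K)\) in \(H^{-\sigma}_{loc}\). By \eqref{eq-subelliptic}, \(w/\beta_K\) converges strongly in \(L^2_{loc}((-1,0)\times B_{50})\) to some \(w_\infty\).

Composing with the flow of \eqref{eq-transport} shows that \(w_\infty\) is independent of \(t\), and that it is the strong local limit of \(w(0,\cdot)/\beta_K\). In particular its \(L^2\) norm is at most one. Moreover \(\hat\Delta_tw_\infty\) depends only on \(t\), so \(\Delta_Gw_\infty\) is constant. Hence \(w_\infty\) is smooth, with universal bounds on \(B_{10}\). By Taylor's formula, it differs from an element of \(\PP\) by \(O(10^{-3m})\) on the limit of the balls \(B_{K'}(100)\). Passing to the frame of \(K'\) multiplies this by \(10^{2m}\). Thus \(\limsup\beta_{K'}/\beta_K\lesssim10^{-m}\), which proves \eqref{eq-decay} for a suitable \(C\).

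Assign to each \(K'\in\NN_{k+m}\) one node \(K\) as above. The nodes assigned to \(K\) have \(\sum|K'|\lesssim|K|\), uniformly in \(m\). Fix \(m\) large, square \eqref{eq-decay}, and sum over the finitely many nodes. The \(\beta\)-terms on the right are absorbed, and Lemma~\ref{lem-alpha} bounds the \(\alpha\)-terms. The levels \(k\le m\) contribute \(O(\EE)\), as is seen by taking \(P=0\) in the base frame and using \eqref{eq-top} and \eqref{eq-glued}.
\end{proof}

\subsection{Orthogonality}
To recover \(P^{(2)}\), it is expressed as a derivative along the fields \(X_i\) of the base frame, which do not depend on the node. Let \(\gamma\) be the characteristic of \(\varphi_P\) through \((t,y)\), and set
\[
h_P(t,y)=\gamma(0)^{[1]}-\gamma(-1)^{[1]}.
\]
For the system \((\hX,0)\), the linearization of \(h_P\) at \(P=0\) is
\[
\int_{-1}^0\sum_j(\hX_j(s)P)\,\hX_j(s)\xi^{[1]}\,ds=\Gamma\nabla P.
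\]
Here \(\nabla\) is the left-invariant first layer gradient, and \(\Gamma\) is a positive definite matrix. Hence in the base frame
\begin{equation}\label{eq-linearized}
X_ih_P=\Gamma\hX_i(t)\nabla P+O(\eps^2)+o(1).
\end{equation}
The main term is constant in space and depends only on \(P^{(2)}\). As a function of \(i\) and \(t\) it determines \(P^{(2)}\), because the fields \(\hX_i(t)\) span the first layer.

\begin{proof}[Proof of Proposition~\ref{prop-square}]
Write \(h_K=h_{P_K^\flat}\). Let \(h^{(k)}=\sum_{K\in\NN_k}\chi_Kh_K\) for \(k\ge1\), and let \(h^{(0)}=h_0\) be the function associated with \(P=0\). Then
\[
\bar h:=(1-\chi_1)h_0+\sum_K\omega_Kh_K=h_0+\sum_{k\ge1}d_k,\qquad d_k=h^{(k)}-\chi_kh^{(k-1)}.
\]
For nearby nodes of equal or adjacent levels, \(P_K^\flat-P_{K'}^\flat=O(\beta_K+\beta_{K'})\) in either frame. Characteristics depend smoothly on the data, so \(h_K-h_{K'}=O(\rho_k(\beta_K+\beta_{K'}))\) in \(C^2\) in that frame. At level 1, the comparison with \(h_0\) uses the bound for \(P=0\) at the end of the proof of Lemma~\ref{lem-beta}. By that lemma, there are numbers \(b_k\) such that in the base frame
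\[
\norm{X_i^jd_k}_{L^2}\lesssim\rho_k^{1-j}b_k\quad(j=0,1,2),\qquad\sum_kb_k^2\lesssim\EE.
\]
For \(l\ge k\), integration by parts gives \(|\langle X_id_k,X_id_l\rangle|\lesssim10^{k-l}b_kb_l\). Since \(Xh_0=o(1)\), it follows that
\begin{equation}\label{eq-orthogonal}
\norm{X\bar h}_{L^2}^2\lesssim\EE.
\end{equation}

For each \(K\in\FF\), choose an associated failing node \((x,k)\). By \eqref{eq-hole}, the tubes \(T_{(x,k)}(1/2)\) have bounded overlap, and on each of them only nodes of level \(k\) contribute to \(\bar h\) and \(\bar V\). On such a tube,
\[
X\bar h=Xh_K+O\Big(\sum\beta_{K'}\Big),
\]
where \(K'\) ranges over \(K\) and the boundedly many contributing nodes. Comparing both polynomials with \(\bar V(0,\cdot)\) on the same tube gives \(P_K^\flat-P_K=O(\beta_K+\sum e_{K'})\) in the frame of \(K\).

Now square \eqref{eq-linearized} with \(P=P_K^\flat\), integrate over the tube, and sum over \(K\). By \eqref{eq-orthogonal}, Lemma~\ref{lem-beta} and \eqref{eq-error},
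\[
\sum_{K\in\FF}|P_K^{(2)}|^2|K|\lesssim\EE+\eps^4+o(1)=o_*(1)\eps^2.\qedhere
\]
\end{proof}

\section{Proofs of the main theorems}\label{sec-proofs}

\subsection{Almost every point is good}
Both main theorems are consequences of the following statement.

\begin{theorem}\label{thm-general}
Let \(M\) be a complete real-analytic sub-Riemannian manifold, let \(Y\subset M\) be nonempty and compact, and let \(c\colon Y\to\RR\) be continuous. For almost every \(x\in M\), the function \(c+\frac12d(\cdot,x)^2\) has exactly one minimum point \(y\in Y\), there is exactly one constant speed length minimizer from \(y\) to \(x\), and this minimizer is normal.
\end{theorem}

\begin{proof}
The claim is that \(M\setminus\good\) is null. Otherwise a model exists by Lemma~\ref{lem-model}(i). Take one of least dimension and carry out the constructions of Sections~\ref{sec-model} and \ref{sec-square}.

Every point of \(\overline{B_1}\setminus\Omega_{k_n}\) lies in the unit ball of a failing node, and hence in \(B_K(6)\) for some \(K\in\FF\). By \eqref{eq-last}, \(\sum_{K\in\FF}|K|\gtrsim1\). The nodes that are not typical contribute \(o(1)\) to this sum. By Proposition~\ref{prop-harmonic}, the typical nodes of \(\FF\) therefore satisfy
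\[
\sum|P_K^{(2)}|^2|K|\gtrsim\eps^2.
\]
For small \(\eps\) and large \(n\), this contradicts Proposition~\ref{prop-square}.
\end{proof}

\subsection{The Minimizing Sard Conjecture}
\begin{proof}[Proof of Theorem~\ref{thm-sard}]
Apply Theorem~\ref{thm-general} with \(Y=\{x_0\}\). Let \(\exp\colon T_{x_0}^*M\to M\) send an initial covector to the endpoint of its normal curve. This map is analytic. By Sard's theorem, almost every \(x\) is good and is not a critical value of \(\exp\).

Let \(p\) be an initial covector of the unique minimizer to such a point \(x\). The map \(\exp\) factors through the endpoint map, and its differential at \(p\) is surjective. So the minimizer is not abnormal, which proves the first claim.

The second claim follows by the usual argument, see \cite[Chapter~11]{ABB}. As \(x'\to x\), the controls of minimizers to \(x'\) converge strongly to the control of the minimizer to \(x\). They are therefore regular, hence normal, and their covectors converge to \(p\). Thus near \(x\) the minimizer is unique and is given by the analytic local inverse of \(\exp\). In particular \(d(x_0,\cdot)^2\) is analytic there. The union of these neighborhoods, with \(x_0\) removed, is the required open set.
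\end{proof}

\subsection{Optimal transport}
\begin{proof}[Proof of Theorem~\ref{thm-monge}]
Let \(Y\) be the support of \(\nu\). By Kantorovich duality \cite[Theorem~5.10]{Vil}, there is a continuous function \(c\colon Y\to\RR\) such that every optimal plan is concentrated on the pairs \((x,y)\) for which \(y\) minimizes \(c+\frac12d(\cdot,x)^2\). By Theorem~\ref{thm-general}, for \(\mu\)-almost every \(x\) there is exactly one such \(y=T(x)\), joined to \(x\) by a unique minimizer, which is normal. So every optimal plan is concentrated on the graph of \(T\), and equals \((\mathrm{id},T)_\#\mu\).
\end{proof}

\section{Examples}\label{sec-examples}

\subsection{Nonsmooth and branching minimizers}
The Carnot groups constructed in \cite{RSS} contain nonsmooth and branching minimizers. The exceptional set in Theorem~\ref{thm-general} therefore cannot be removed, even for the normality claim alone. On the other hand, by Theorem~\ref{thm-sard} and left invariance, every Carnot group has a closed null set \(S\) such that a minimizer from \(x\) to \(y\) can be nonsmooth only if \(x^{-1}y\in S\).

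\subsection{A shear}
The following example shows why the second order information in Section~\ref{sec-square} is obtained only on average. Consider the free Carnot group of rank 3 and step 3, with generators \(X_0,X_1,X_2\) and horizontal coordinates \(x_0,x_1,x_2\). By \cite[Lemma~3.1]{Hak}, for every \(\lambda\in\RR\) there is a polynomial \(P\) with
\[
X_0P=-\tfrac12\lambda^2x_2^2,\qquad X_1P=\lambda x_2,\qquad X_2P=0.
\]
Along the trajectories of \(\dot x=X_0+v_1X_1+v_2X_2\),
\[
\frac{d}{dt}P=\lambda x_2v_1-\tfrac12\lambda^2x_2^2\le\tfrac12|v|^2,
\]
with equality exactly for the constant control \(v=(\lambda x_2,0)\). Pulling back by the flow of \(X_0\) gives a system independent of \(\lambda\), together with a dominated function. Through every point there is a calibrated curve that is defined for all times and has constant control. Nevertheless \(X_2X_1P=\lambda\) is arbitrary. So straightness of the calibrated curves gives no pointwise bound on the second derivatives.

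\end{document}
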